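\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\E{\mathbb{E}}
\def\HH{\mathsf{H}}
\def\hh{\mathsf{h}}
\def\eps{\varepsilon}
\def\le{\leqslant}
\def\ge{\geqslant}
\newcommand{\mods}[1]{\ (\mathrm{mod}^{*}\,#1)}

\title{Vojta's conjecture and the Erd\H{o}s--Szemer\'edi sum--product problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{center}Annotation\end{center}
{\it\small We prove that Vojta's conjecture implies the Erd\H{o}s--Szemer\'edi conjecture for the integers, with any number of summands and factors: $\max\{|kA|,|A^k|\}\ge |A|^{k-o(1)}$. The proof needs only one explicit inequality on congruences between divisors. Without any hypothesis, we prove the Erd\H{o}s--Szemer\'edi conjecture for all sets closed under taking divisors.}

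\section{Introduction}

\subsection{General results on sums and products}

For a finite set $A$ of numbers, let $lA$ be the set of sums of $l$ elements of $A$, and $A^k$ the set of products of $k$ elements. Erd\H{o}s and Szemer\'edi \cite{ES} conjectured that, for fixed $k\ge2$ and $A\subset\Z$,
\begin{equation}\label{f:ES}
\max\{|kA|,|A^k|\}\ge |A|^{k-o(1)}\,.
\end{equation}
For $k=2$ the known exponent is slightly above Solymosi's $4/3$, see \cite{So,Cu,ZWZ}. For large $k$, Bourgain and Chang \cite{BC} found an exponent tending to infinity, and P\'alv\"olgyi and Zhelezov \cite{PZ} obtained $c\log k/\log\log k$. Our starting point is Shkredov's paper \cite{Sh}, whose Theorem~8 derives the exponent $(\log k)^{1/2-o(1)}$ from a low--energy decomposition.

Recently Bloom, Sawin, Schildkraut and Zhelezov \cite{BSSZ} disproved \eqref{f:ES} over the reals, where the exponent can be as small as $C\log k/\log\log k$. So a proof for the integers has to use arithmetic. We show that one Diophantine inequality is enough.

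For $j\ge1$ and nonzero rationals $x,y$, write $x\equiv y\mods{p^j}$ if $v_p(x/y-1)\ge j$, where $v_p$ is the $p$--adic valuation. For $x=(x_1,\dots,x_r)\in\Q_{>0}^r$ put
\[
N(x)=\prod_p p^{\,\max_i v_p(x_i)-\min_i v_p(x_i)}\,.
\]
If the $x_i$ are integers with no common factor, this is their least common multiple.

\begin{conjecture}\label{c:G}
For every $r\ge3$ there is a nonconstant polynomial $F_r$ in $r$ variables with the following property. Let $x\in\Q_{>0}^r$ and $F_r(x)\ne0$. For each $p$ in a finite set of primes let $j_p\ge1$, and let $I_p\subseteq\{1,\dots,r\}$ be such that the $x_i$, $i\in I_p$, are all congruent $\mathrm{mod}^*\,p^{j_p}$. Then
\begin{equation}\label{f:G}
\sum_p(|I_p|-2)\,j_p\log p\le 3\log N(x)\,.
\end{equation}
\end{conjecture}

For example, \eqref{f:G} implies that $N$ has $O_\theta(1)$ divisors in a reduced residue class modulo $m\ge N^\theta$. Lenstra \cite{Le} proved this for $\theta>1/4$. The next statement follows Silverman's idea \cite{Si} of applying Vojta's conjecture to blow--ups. It is proved in the Appendix.

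\begin{theorem}\label{t:Vojta}
Vojta's conjecture for rational points over $\Q$ implies Conjecture~\ref{c:G}.
\end{theorem}

Our main result is the following. The case $k=l$ is \eqref{f:ES}.

\begin{theorem}\label{t:main}
Assume Conjecture~\ref{c:G}. Let $k,l\ge2$ and $\eps>0$. Then every sufficiently large finite set $A\subset\Q$ satisfies
\[
|A^k|\ge|A|^{k-\eps}\qquad\mbox{or}\qquad |lA|\ge|A|^{l-\eps}\,.
\]
\end{theorem}

It comes from a statement about three sets.

\begin{theorem}\label{t:three}
Assume Conjecture~\ref{c:G}. Let $\eps\in(0,1)$ and $\Lambda\ge1$. Let $A,C\subset\Q_{>0}$ and $B\subset\Q$ be nonempty finite sets with $|B|,|C|\le|A|^\Lambda$ and $|A|\ge n_0(\eps,\Lambda)$. Then
\[
|AC|\le|A|^{1-\eps}|C|\qquad\Longrightarrow\qquad|A+B|\ge|A|^{1-\eps}|B|\,.
\]
\end{theorem}

To deduce Theorem~\ref{t:main}, pass to the larger of the positive and negative parts of $A$, so that we may assume $A\subset\Q_{>0}$. If $|A^k|<|A|^{k-k\eps}$, then $|A\cdot A^i|<|A|^{1-\eps}|A^i|$ for some $1\le i<k$. Theorem~\ref{t:three} with $C=A^i$ and $B=A,2A,\dots,(l-1)A$ gives $|lA|\ge|A|^{l-l\eps}$, and $\eps$ is arbitrary.

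These two theorems are conditional. We cannot prove Conjecture~\ref{c:G}, so \eqref{f:ES} remains open in general. The hypothesis enters only through Lemma~\ref{l:spread}, and the constant $3$ in \eqref{f:G} could be replaced by any $o(\sqrt r)$.

\subsection{Unconditional results}

Call a set of positive integers {\it divisor--closed} if it contains all divisors of its elements. The $y$--smooth numbers up to $x$ form such a set, and so does the set $\mathcal D(N)$ of all $\tau(N)$ divisors of $N$.

\begin{theorem}\label{t:closed}
If $A$ is divisor--closed, then the conclusions of Theorems~\ref{t:main} and~\ref{t:three} hold without any hypothesis.
\end{theorem}

Since $|\mathcal D(N)\mathcal D(N)|\le\tau(N)^{\log_23}$, we obtain

\begin{corollary}
For fixed $l$ one has $|l\mathcal D(N)|=\tau(N)^{l-o(1)}$ as $\tau(N)\to\infty$.
\end{corollary}

Sets of divisors are the standard examples with few sums and few products when $k$ grows with $|A|$, see \cite{ES}, \cite{PZ} and \cite[Theorem~6]{Sh}. Their elements can have $\gg\log|A|$ prime factors. Earlier work on special classes assumes far fewer. For elements with $o(\log|A|/\log\log|A|)$ prime factors, Agrawal, Bloom and Petridis \cite{ABP}, improving on \cite{HRSZ}, obtained the exponent $12/7$ for $k=2$ and $(2k+1)/3$ in general. For estimates in a fixed number field see \cite{LC,ZZW}.

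Let us describe the method. We write $a+b=\xi w+b$ with $w=ac$ and $\xi=1/c$. This gives incidences between points $(w,b)$ and lines of slope $\xi$. If $AC$ is small, a point says little about the slope. Our main lemma examines an incidence at one prime $p$ and finds three possibilities. The line reveals much about the point, or the point reveals $v_p(\xi)$ approximately, or $\xi$ lies in one of boundedly many classes modulo a power of $p$. Conjecture~\ref{c:G} makes the third case rare, and the second cannot occur all the time. So the line almost determines the point, which means that $A+B$ is large.

The use of valuations in this problem goes back to Chang \cite{Ch}. Decision trees of valuations appear in \cite{PZ}, and the division of primes into popular and rare ones appears in \cite{HRSZ}. Our entropy bookkeeping is influenced by \cite{GGMT}.

\section{Definitions and preliminaries}

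Logarithms are natural and random variables take finitely many values. We write $\HH$ for Shannon entropy, $\mathsf I$ for mutual information and $\hh$ for the binary entropy function. Put
\[
\psi(x,y)=x\log(1+y/x)+y\log(1+x/y)\,.
\]
This function increases in each variable, and
\[
\psi(x,y)\le x\log(1+y/x)+x\,,\qquad \psi(x,y)\le2\sqrt{xy}\,.
\]
Let $E,F$ be events with $\PP(E)=x\le1/2$, $\PP(F\setminus E)\le y$ and $\PP(E\setminus F)\le tx$, where $t\le1$. Splitting according to $F$ gives
\begin{equation}\label{f:events}
\HH(1_E\mid1_F)\le\psi(x,y)+\psi(tx,1)\le\psi(x,y)+\omega(t)\,\hh(x)\,,
\end{equation}
where $\omega(t)=t+2t\log(2e/t)$ tends to zero with $t$.

\begin{lemma}\label{l:rare}
For every $\gamma>0$ there is $q_1>0$ with the following property. If $U,U'$ are independent random integers and $\PP(U'\ne0)\le q_1$, then
$\HH(U\mid U+U')\le\gamma(\HH(U)+\HH(U'))$.
\end{lemma}
\begin{proof}
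Let $E=\{U'\ne0\}$ and $x=\PP(E)$. Let $u_0$ be a most likely value of $U$ and $y=\PP(U\ne u_0)$. We have
\[
\HH(U\mid U+U')\le\HH(1_E\mid U+U')+x\HH(U)\,.
\]
Below $o(1)$ refers to $q_1\to0$. If $y\ge\sqrt x$, then $\hh(x)=o(1)y$, and $y\le\HH(U)$. Otherwise apply \eqref{f:events} with $F=\{U+U'\ne u_0\}$ and $t=y$. It gives
$\HH(1_E\mid 1_F)\le x+y+\omega(y)\hh(x)=o(1)(\hh(x)+\hh(y))$.
Finally, $\hh(x)\le\HH(U')$ and $\hh(y)\le\HH(U)$.
\end{proof}

We also use the Schwartz--Zippel lemma: if $x_1,\dots,x_r$ are independent with all atoms at most $\beta$, and $F\ne0$ is a polynomial, then $\PP(F(x)=0)\le\beta\deg F$.

Let $W,Z\subset\Q$ be finite. A {\it line} is a set $\{(w,z):\xi w+z=y\}$, where $\xi\in\Q_{>0}$ is its {\it slope}. An {\it incidence} is a triple $(w,z,\xi)$ with $(w,z)\in W\times Z$. It lies on the line of slope $\xi$ through the {\it point} $(w,z)$.

Fix a prime $p$. A {\it ball of level $m$} is a set $\{y\in\Q:v_p(y-x)\ge m\}$. Let $X\subset\Q$ be finite and $|X|>K>1$. A ball is {\it $K$--heavy} if it contains at least $|X|/K$ elements of $X$. For $x\in X$ let $n_K(x)$ be the largest level of a $K$--heavy ball containing $x$. Let $\mathsf b_K(x)$ be the ball of level $n_K(x)+1$ containing $x$. We need two facts.
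\begin{itemize}
\item[(i)] The balls $\mathsf b_K(x)$ are maximal among balls that are not $K$--heavy, so any two are equal or disjoint. If $\mathsf b_K(x)\ne\mathsf b_K(x')$, then $v_p(x-x')\le\min\{n_K(x),n_K(x')\}$.
\item[(ii)] There is a set $X_K\subseteq X$ of size at most $K$ meeting every $K$--heavy ball: take one element from each minimal such ball. Thus every $x\in X$ has some $x^*\in X_K$ with $v_p(x-x^*)\ge n_K(x)$.
\end{itemize}

\section{General results on incidences}

Let $1<K_1\le K_2<\min\{|W|,|Z|\}$, let $p$ be a prime and let $j\ge1$. For an incidence $(w,z,\xi)$ put
\[
a=n_{K_1}(z),\quad a'=n_{K_2}(z),\quad b=n_{K_1}(w)+v_p(\xi),\quad b'=n_{K_2}(w)+v_p(\xi)\,.
\]
Here the levels and balls of $z$ refer to $Z$, and those of $w$ to $W$. The incidence has exactly one of five {\it types}. Each nonzero type {\it selects} a ball.
\[
\begin{array}{cll}
\mbox{type}&\mbox{condition}&\mbox{selected ball}\\ \hline
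0&|a-b|<j&\\
1&a\le b-j,\ \ a'<b&\mathsf b_{K_2}(z)\\
2&a\le b-j,\ \ a'\ge b&\mathsf b_{K_1}(z)\\
3&b\le a-j,\ \ b'<a&\mathsf b_{K_2}(w)\\
4&b\le a-j,\ \ b'\ge a&\mathsf b_{K_1}(w)
\end{array}
\]
The type depends on $\xi$ only through $v_p(\xi)$. The selected ball is determined by the type and the point. In type $0$ we have
\begin{equation}\label{f:type0}
|v_p(\xi)-u|<j\,,\qquad\mbox{where }u=u(w,z)=n_{K_1}(z)-n_{K_1}(w)\,.
\end{equation}
Let $\mathcal R$ be the set of nonzero quotients $(z_1^*-z_2^*)/(w_2^*-w_1^*)$ with $z_i^*\in Z_{K_2}$ and distinct $w_i^*\in W_{K_2}$. Then $|\mathcal R|\le K_2^4$. A slope is {\it resonant} if it is congruent $\mathrm{mod}^*\,p^j$ to an element of $\mathcal R$.

\begin{lemma}\label{l:core}
The incidences of a given nonzero type on a given line select at most $K_1$ different balls. If the type is $2$ or $4$ and the slope is not resonant, they select at most one ball.
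\end{lemma}
\begin{proof}
Let the line be $\xi w+z=y$. We treat types $1$ and $2$. For types $3$ and $4$, divide the equation by $\xi$ and exchange the roles of $W$ and $Z$.

Choose $w^*\in W_{K_1}$ as in (ii). Then $v_p(y-\xi w^*-z)\ge b$. The selected ball has level at most $b$, so it contains $y-\xi w^*$. By (i) it is determined by $w^*$. This proves the first claim.

Now let two incidences $(w_i,z_i,\xi)$ of type $2$ on the line select different balls. Put $m=v_p(z_1-z_2)$. By (i), $m\le\min\{a_1,a_2\}$, and hence $a_i'\ge b_i\ge m+j$. By (ii), and since $K_1$--heavy balls are $K_2$--heavy, there are $z_i^*\in Z_{K_2}$ and $w_i^*\in W_{K_2}$ with
\[
v_p(z_i-z_i^*)\ge m+j\,,\qquad v_p(\xi(w_i-w_i^*))\ge m+j\,.
\]
The number $z_1-z_2=\xi(w_2-w_1)$ has valuation $m$. Therefore both $z_1^*-z_2^*$ and $\xi(w_2^*-w_1^*)$ are congruent to it $\mathrm{mod}^*\,p^j$, and $\xi$ is resonant.
\end{proof}

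Our first consequence is an incidence bound. For a related result on unit distances, proved by the subspace theorem, see \cite{Sc}.

\begin{proposition}\label{p:rank}
For every $\eps\in(0,1)$ there is $C_\eps$ with the following property. Let $\mathcal P\subseteq W\times Z$, and let $\mathcal L$ be a finite set of lines. Suppose that there are $s$ primes whose valuations distinguish all the slopes occurring in $\mathcal L$. Then the number of incidences between $\mathcal P$ and $\mathcal L$ is at most
\[
D=C_\eps^{s+1}(|W||Z|)^\eps(|\mathcal P|+|\mathcal L|)\,.
\]
\end{proposition}
\begin{proof}
Take $K_1=8^{1/\eps}$, $K_2=(8K_1)^{1/\eps}$ and $C_\eps=2(K_2^4+1)$. We use induction on $s+|W|+|Z|$. If $s=0$, there are at most $|\mathcal P|$ incidences. If $\min\{|W|,|Z|\}\le K_2$, there are at most $K_2|\mathcal L|$. Otherwise let $p$ be one of the $s$ primes and take $j=1$.

Group the incidences that are resonant or of type $0$ according to $v_p(\xi)$. Each point occurs in at most $K_2^4+1$ groups and each line in at most one. In each group $s-1$ primes suffice. So these incidences number at most $D/2$.

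Group the others by type and selected ball. For a fixed type, each point occurs in at most one group. In types $2$ and $4$ each line occurs at most once, and $|W||Z|$ drops by a factor $K_1$. Each of these types contributes at most $K_1^{-\eps}D=D/8$. In types $1$ and $3$ each line occurs at most $K_1$ times, and $|W||Z|$ drops by a factor $K_2$. Each contributes at most $K_1K_2^{-\eps}D=D/8$.
\end{proof}

The factor $C_\eps^{s}$ is too large when $s$ is comparable with $\log|W||Z|$. For this range we use the following {\it decoding process}. From now on $K_1=K$ and $K_2=\exp(\log^2K)$, where $K$ is large.

Suppose that each slope comes with a finite list of pairs $(p,j)$, called {\it tests}. Given an incidence $(w,z,\xi)$, we go through the tests of $\xi$ and maintain {\it current sets} containing $w$ and $z$, initially $W$ and $Z$. If before some test one of the current sets has at most $K_2$ elements, the incidence is {\it decoded} and nothing changes any more. Otherwise we perform a {\it step}: we find the type of the incidence with respect to the current sets and the test. If the type is nonzero, we intersect the relevant set with the selected ball. The step is {\it resonant} if $\xi$ is resonant for the sets and the test used in it.

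\begin{lemma}\label{l:decode}
Let $\eps>0$, $\Lambda\ge1$ and $K\ge K_0(\eps,\Lambda)$. Suppose that $\log(|W||Z|)\le\Lambda L$ and that each slope has at most $\Lambda L$ tests. Then every incidence has at most $\Lambda L/\log K$ steps of nonzero type. Moreover, every line carries at most $K_2e^{\eps L}$ incidences that are decoded with at most $L/\log^2K$ resonant steps.
\end{lemma}
\begin{proof}
A step of nonzero type divides the product of the sizes of the current sets by at least $K$. This gives the first claim. In the same way, there are at most $\Lambda L/\log^2K$ steps of types $1$ and $3$.

Fix a line, and with it the list of tests. Pad the sequence of types with zeros. With $x=1/\log K$, the number of possible sequences is at most
\[
x^{-\Lambda Lx}(1+4x)^{\Lambda L}\le\exp\Big(\Lambda L\,\frac{\log\log K+4}{\log K}\Big)\,.
\]
Fix one sequence. The possible histories of the current sets form a tree. By Lemma~\ref{l:core}, a vertex has at most $K$ children, and it has more than one only at a resonant step or a step of type $1$ or $3$. The histories we count pass through at most $(\Lambda+1)L/\log^2K$ such vertices. Hence there are at most $\exp((\Lambda+1)L/\log K)$ of them. At the end of each, the line has at most $K_2$ points in the product of the current sets. Multiplying these bounds proves the lemma.
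\end{proof}

\begin{proposition}\label{p:cube}
Let $\eps>0$ and $\Lambda\ge1$. Let $N$ be a product of $d\ge d_0(\eps,\Lambda)$ distinct primes, and let $|W||Z|\le e^{\Lambda d}$. Then $|\xi W+Z|\ge e^{-\eps d}|W||Z|$ for some $\xi\mid N$.
\end{proposition}
\begin{proof}
Take $K\ge K_0(\eps/2,\Lambda)$ with $\log K\ge16\Lambda$, and put $R=\lceil4K_2^4\log^2K\rceil$. We may assume $d\ge2R$. Let $G$ consist of the $R$ smallest prime factors of $N$, and let $p_1,\dots,p_T$ be the others. Choose $w\in W$, $z\in Z$, $g\in G$ and $e\in\{0,1\}^T$ uniformly and independently. Put $\xi=g\prod_tp_t^{e_t}$ and use the tests $(p_1,1),\dots,(p_T,1)$.

The current sets before the $t$th test depend only on $w,z,e_1,\dots,e_{t-1}$. By \eqref{f:type0}, at most one value of $e_t$ gives type $0$. So the expected number of steps of nonzero type is at least $\frac T2\,\PP(\mbox{not decoded})$. It is also at most $\Lambda d/\log K$. Hence the incidence is decoded with probability at least $3/4$.

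The current sets never depend on $g$, and the elements of $G$ are distinct modulo each $p_t$. So the expected number of resonant steps is at most $TK_2^4/R\le d/(4\log^2K)$. By Markov's inequality, at least half of all incidences are among those counted in Lemma~\ref{l:decode} with $L=d$. Exactly $|\xi W+Z|$ lines of slope $\xi$ meet $W\times Z$. Therefore $\E|\xi W+Z|\ge|W||Z|/(2K_2e^{\eps d/2})$.
\end{proof}

\section{On divisor--closed sets}

\begin{proof}[Proof of Theorem~\ref{t:closed}]
It suffices to prove the conclusion of Theorem~\ref{t:three}. Put $n=|A|$, $L=\log n$ and $\gamma=\eps/(12\Lambda)$. Take $q_1$ from Lemma~\ref{l:rare} and put $q=\gamma q_1$. Let $\kappa>0$ be small in terms of $\eps,\Lambda,q$.

For a set $S$ of primes, let $A_S$ consist of the elements of $A$ divisible by all of them. Start with $S=\emptyset$. While $|S|<\kappa L$ and some prime outside $S$ divides at least $q|A_S|$ elements of $A_S$, add this prime to $S$. At the end, $|S|\le\kappa L+1$ and $|A_S|\ge q^{|S|}n\ge n^{1-\eps/4}$.

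Suppose first that $|S|\ge\kappa L$. Put $N=\prod_{p\in S}p$ and $W=\{a/N:a\in A_S\}$. As $A$ is divisor--closed, $\xi W\subseteq A$ for all $\xi\mid N$. Proposition~\ref{p:cube} gives $|A+B|\ge e^{-|S|}|A_S||B|\ge n^{1-\eps}|B|$.

Otherwise, each prime outside $S$ divides fewer than $q|A_S|$ elements of $A_S$. Choose $a\in A_S$ and $c\in C$ uniformly and independently. Then
\[
\HH(c\mid ac)\ge\log(|A_S||C|/|AC|)\ge3\eps L/4\,.
\]
Let $c'=(v_p(c))_{p\notin S}$. We bound $\HH(c'\mid ac)$ by the chain rule, revealing $v_p(a)$ and $v_p(c)$ for $p\notin S$ in increasing order. Given the earlier values, $U=v_p(c)$ and $U'=v_p(a)$ are independent, and $ac$ determines $U+U'$. By Markov's inequality, Lemma~\ref{l:rare} applies outside an event of probability at most $\gamma$, and this event depends only on $a$. On it we use $\HH(U\mid U+U')\le\HH(U)$. Summing over $p$, we get
\[
\HH(c'\mid ac)\le\gamma(\HH(a)+2\HH(c))\le\eps L/4\,.
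\]
Hence for some level set $C'\subseteq C$ of $c'$, and $c$ uniform in $C'$, we have $\HH(c\mid ac)\ge\eps L/2$.

Let $r(w)\le n$ count the representations $w=ac$ with $a\in A_S$ and $c\in C'$. Then $\E\log r(ac)\ge\eps L/2$. Put $W=\{w:r(w)\ge n^{\eps/4}\}$ and $M=\sum_{w\in W}r(w)$. It follows that
\[
M\ge\tfrac\eps4|A_S||C'|\qquad\mbox{and}\qquad|W|\le Mn^{-\eps/4}\,.
\]
The points of $W\times B$ have at least $M|B|$ incidences with the lines $w/c+z=y$, where $c\in C'$ and $y\in A+B$. The slopes are distinguished by their valuations at $S$. Apply Proposition~\ref{p:rank} with exponent $\eps/(50\Lambda)$. For small $\kappa$ it gives
\[
M|B|\le n^{\eps/8}\big(|W||B|+|C'||A+B|\big)\,.
\]
The first term on the right is at most $M|B|/2$. Thus $|A+B|\ge\frac\eps8n^{1-3\eps/8}|B|$, which is enough.
\end{proof}

\section{Valuations and the product set}

For general sets we have to choose the primes adaptively. We first show that heavy tails of a valuation can be removed at a small cost.

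Let $V$ be a random integer and $0<q<1/8$. Define $\alpha$ and $\ell\ge0$ by
\[
\alpha=\min\{m:\PP(V\le m)\ge q\}\,,\qquad\alpha+\ell=\min\{m:\PP(V\le m)>1-q\}\,.
\]
Then $\PP(|V-\alpha|>\ell)<2q$. The $\ell$ integers $m\in[\alpha,\alpha+\ell)$ satisfy $q\le\PP(V\le m)\le1-q$.

\begin{lemma}\label{l:tails}
For every $\gamma\in(0,1)$ there are $q$ and $C_0$ with the following property. If $\E(V-\alpha)^2>C_0\ell^2$, then there is a nonconstant $\{0,1\}$--valued function $f=f(V)$ such that, for every random integer $U$ independent of $V$, either
\[
\HH(f\mid U+V)\le\gamma\HH(f)\,,
\]
or $\HH(g\mid U+V)\le\gamma\HH(g)$ for some nonconstant function $g=g(U)$.
\end{lemma}
\begin{proof}
Translate so that $\alpha=0$ and $0$ is a median of $U$. Below $o(1)$ refers to $q\to0$. Put
\[
J=2\lceil1/q\rceil\,,\qquad n_i=3^iJ\ell\,,\qquad t_i=(2q)^{(1+\gamma/2)^i}\qquad(i\ge0)\,.
\]
Say that a variable $X$ {\it fails at $i$} if $\PP(|X|>n_i)>t_i$. The variable $V$ does not fail at $0$. If it never fails, then $\E V^2\le C_0\ell^2$ with $C_0=J^2(1+\sum_i9^{i+1}t_i)$. This includes the case $\ell=0$, where $V=0$. So $V$ fails for the first time at some $i\ge1$, and we take $f=1_{|V|>n_i}$.

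Suppose that neither $U$ nor $V$ fails at $m-1$, and that one of them, $X$, fails at $m$. Take $E=\{|X|>3n_{m-1}\}$ and $F=\{|U+V|>2n_{m-1}\}$. Then $t_m<x=\PP(E)\le t_{m-1}$, and
\[
\PP(F)\le2t_{m-1}\le2x^{1-\gamma/2}\,,\qquad\PP(E\setminus F)\le t_{m-1}x\,.
\]
By \eqref{f:events}, $\HH(1_E\mid U+V)\le(\gamma/2+o(1))\hh(x)$. If $U$ does not fail before $i$, we apply this with $X=V$ and $m=i$. If $U$ first fails at some $m$ with $1\le m<i$, we apply it with $X=U$ and take $g=1_E$.

It remains to treat the case when $U$ fails at $0$. Changing both signs if necessary, we have $\PP(U>J\ell)>q$. Among $s=2\ell,4\ell,\dots,J\ell$ there is one with $\PP(s-2\ell<U\le s)\le q$. (If $\ell=0$, take $s=0$.) Put $E=\{U>s\}$ and $F=\{U+V>s-\ell\}$. Then $q<x=\PP(E)\le1/2$, $\PP(F\setminus E)\le3q$ and $\PP(E\setminus F)\le2qx$. By \eqref{f:events},
\[
\HH(1_E\mid U+V)\le2\sqrt{3qx}+\omega(2q)\hh(x)=o(1)\hh(x)\,,
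\]
uniformly in $q<x\le1/2$. We take $g=1_E$.
\end{proof}

Fix $\gamma,q,C_0$ as in the lemma. For a finite set $\nu\subset\Q_{>0}$ with $|\nu|\ge2$, let $\alpha_p,\ell_p$ be the parameters of $V=v_p(\xi)$, where $\xi$ is uniform in $\nu$. Call $\nu$ {\it tame} if
\begin{equation}\label{f:tame}
\E(v_p(\xi)-\alpha_p)^2\le C_0\ell_p^2\qquad\mbox{for all primes }p\,,
\end{equation}
and {\it wild} otherwise. Distinct positive rationals differ in some valuation, so a tame set has $\ell_p\ge1$ for some $p$.

An {\it admissible tree} on $\Xi\subset\Q_{>0}$ has root $\Xi$ and singletons as leaves. Every other node $\nu$ is split into the two level sets of a nonconstant function $f_\nu:\nu\to\{0,1\}$. At a wild node, $f_\nu$ must be the function given by Lemma~\ref{l:tails} for a prime violating \eqref{f:tame}. At a tame node it is arbitrary.

\begin{lemma}\label{l:wild}
Fix an admissible tree on $\Xi$. Let $\xi$ be uniform in $\Xi$, let $Y$ be an independent random positive rational, and put $w=Y/\xi$. Then
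\[
\Phi(Y,\Xi):=\sum_{\nu\ \mathrm{wild}}\PP(\xi\in\nu)\,\HH(f_\nu(\xi)\mid w,\ \xi\in\nu)\le\gamma\big(\HH(Y)+\log|\Xi|\big)\,.
\]
\end{lemma}
\begin{proof}
We use induction on $|\Xi|+|\mathrm{supp}\,Y|$, the case $|\Xi|=1$ being trivial. Let $f=f_\Xi(\xi)$. By induction, the two subtrees contribute at most $\gamma(\HH(Y)+\log|\Xi|-\HH(f))$. This suffices if the root is tame, or if $\HH(f\mid w)\le\gamma\HH(f)$.

In the remaining case apply Lemma~\ref{l:tails} with $U=-v_p(Y)$, so that $U+V=-v_p(w)$. We get a nonconstant function $g$ of $Y$ with $\HH(g\mid w)\le\gamma\HH(g)$. Conditioning on $g$ leaves $\xi$ uniform and independent of $Y$. By the chain rule along the tree,
\[
\Phi(Y,\Xi)-\E_g\,\Phi((Y\mid g),\Xi)\le\sum_{\nu}\PP(\xi\in\nu)\,\mathsf I(f_\nu(\xi);g\mid w,\ \xi\in\nu)=\mathsf I(\xi;g\mid w)\le\gamma\HH(g)\,,
\]
where the sum runs over all nodes other than leaves. By induction, $\E_g\,\Phi((Y\mid g),\Xi)\le\gamma(\HH(Y)-\HH(g)+\log|\Xi|)$. Adding these inequalities completes the proof.
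\end{proof}

\section{The sum--product conjecture}

Conjecture~\ref{c:G} is used in the following form.

\begin{lemma}\label{l:spread}
Assume Conjecture~\ref{c:G}. Let $r\ge3$ and $r_0=r^2\deg F_r$. Let $\mu$ be a finitely supported probability measure on $\Q_{>0}$, and let $\mu^\circ$ be its restriction to the atoms of mass at most $1/r_0$. For $p$ in a finite set $S$ of primes let $j_p\ge1$, and let $\pi_p$ be the largest $\mu^\circ$--mass of a class $\mathrm{mod}^*\,p^{j_p}$. Then for any integers $\alpha_p$
\[
\sum_{p\in S}\pi_pj_p\log p\le\frac3r\sum_{p\in S}j_p\log p+\frac6{\sqrt r}\sum_p\big(\E_\mu(v_p-\alpha_p)^2\big)^{1/2}\log p\,.
\]
\end{lemma}
\begin{proof}
Let $\beta$ be the total mass of $\mu^\circ$. If $\beta\le1/r$, the claim follows from $\pi_p\le\beta$. Otherwise sample $x_1,\dots,x_r$ independently from $\mu^\circ/\beta$. By the Schwartz--Zippel lemma, $F_r(x)=0$ with probability at most $1/r$.

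Let $I_p$ be the set of $i$ for which $x_i$ lies in a fixed class of mass $\pi_p$. Then $\E|I_p|=r\pi_p/\beta$. Using \eqref{f:G} when $F_r(x)\ne0$, and $|I_p|\le r$ otherwise, we get
\[
\sum_{p\in S}(r\pi_p/\beta-3)\,j_p\log p\le3\,\E\log N(x)\,.
\]
Moreover,
\[
\E\big(\max_iv_p(x_i)-\min_iv_p(x_i)\big)\le2\,\E\max_i|v_p(x_i)-\alpha_p|\le2\big(r\beta^{-1}\E_\mu(v_p-\alpha_p)^2\big)^{1/2}\,.
\]
It remains to multiply by $\beta/r$ and use $\beta\le1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:three}]
Put $L=\log|A|$, $W=AC$, $Z=B$ and $\Xi=\{1/c:c\in C\}$. Choose $a\in A$, $z\in B$ and $\xi\in\Xi$ uniformly and independently, and put $w=a/\xi$. Then $(w,z,\xi)$ is uniform on a set of $|A||B||C|$ incidences. Since $\xi w+z=a+z$, they lie on at most $|C||A+B|$ lines. The assumption on $AC$ gives
\begin{equation}\label{f:lower}
\HH(\xi\mid w,z)=\HH(a,\xi)-\HH(w)\ge\eps L\,.
\end{equation}

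We choose the parameters in the following order.
\begin{itemize}
\item Put $\gamma=\eps/(20\Lambda)$, and take $q,C_0$ from Lemma~\ref{l:tails}.
\item Put $\Lambda_1=3\Lambda/q$ and $T=\lceil\Lambda L/q\rceil$. Then $T$ and $\log(|W||Z|)$ are at most $\Lambda_1L$.
\item Take $\eta\in(0,1/10)$ with $\Lambda_1(\hh(5\eta)+5\eta\log12)\le\eps/10$.
\item Take $K\ge K_0(\eps/2,\Lambda_1)$ with $\log K\ge3/\eta$, and put $\eta_1=\eps/(4\Lambda\Lambda_1\log^2K)$.
\item Take $r\ge3$ with $K_2^4\eta^{-1}(3/r+6\sqrt{C_0/r})\le\eta_1/3$, and put $r_0=r^2\deg F_r$.
\end{itemize}
Finally, $L$ is large in terms of all the constants above.

\medskip\noindent{\it Step 1: the tree.}
We construct an admissible tree on $\Xi$, starting from the root. At a tame node $\nu$ we shall choose a prime $p$ with $\ell_p\ge1$ and an integer $m\in[\alpha_p,\alpha_p+\ell_p)$. We then put $f_\nu(\xi)=1_{v_p(\xi)\le m}$ and attach to $\nu$ the test $(p,j_p)$, where $j_p=\lceil\eta\ell_p\rceil$. The tests of a slope are those at the tame nodes on its path. Both children of a tame node have size at most $(1-q)|\nu|$, so a path contains at most $T$ tame nodes.

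Let $\nu$ be tame, and suppose that all choices above it have been made. Run the decoding process. For an incidence with $\xi\in\nu$, let $\sigma$ be its pair of current sets on reaching $\nu$. Let $\mu_{\nu,\sigma}$ be the conditional law of $\xi$ given $\xi\in\nu$ and $\sigma$. The incidence is {\it exposed} at $\nu$ if $\mu_{\nu,\sigma}(\xi)>1/r_0$. It is {\it active} at $\nu$ if it is neither decoded nor exposed at $\nu$ or at any earlier tame node. A step of type $0$ is {\it mispredicted} if $1_{u\le m}\ne f_\nu(\xi)$, with $u$ as in \eqref{f:type0}. We claim that $p$ and $m$ can be chosen so that
\begin{equation}\label{f:choice}
\PP(\mbox{active, mispredicted}\mid\xi\in\nu)\le3\eta\,,\qquad
\PP(\mbox{active, resonant}\mid\xi\in\nu)\le\eta_1\,.
\end{equation}

Put $\Omega=\sum_p\ell_p\log p>0$. Choose $p$ with probability $\ell_p\log p/\Omega$, and then $m$ uniformly. Neither the type nor $u$ depends on $m$. In type $0$ we have $|v_p(\xi)-u|\le j_p-1<\eta\ell_p$. So the first probability in \eqref{f:choice} is at most $\eta$ on average.

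Given $\sigma$ and $p$, the resonant slopes lie in at most $K_2^4$ classes $\mathrm{mod}^*\,p^{j_p}$. Active incidences are not exposed. Hence the second probability is at most $K_2^4\,\E_\sigma\pi_p$, where $\pi_p$ is defined as in Lemma~\ref{l:spread} for $\mu_{\nu,\sigma}$. The average of $\mu_{\nu,\sigma}$ over $\sigma$ is the uniform measure on $\nu$. By Jensen's inequality and \eqref{f:tame},
\[
\E_\sigma\big(\E_{\mu_{\nu,\sigma}}(v_p-\alpha_p)^2\big)^{1/2}\le\sqrt{C_0}\,\ell_p\qquad\mbox{for every }p\,.
\]
Apply Lemma~\ref{l:spread} with $S=\{p:\ell_p\ge1\}$, and use $\eta\ell_p\le j_p\le\ell_p$. We obtain
\[
\eta\sum_{p\in S}(\E_\sigma\pi_p)\,\ell_p\log p\le\big(3/r+6\sqrt{C_0/r}\big)\,\Omega\,.
\]
So the second probability is at most $\eta_1/3$ on average. By Markov's inequality, some pair $(p,m)$ satisfies both bounds in \eqref{f:choice}.

\medskip\noindent{\it Step 2: many incidences are decoded.}
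Follow the path of $\xi$ and write a transcript $\Pi$. At a wild node, write $f_\nu(\xi)$. At a tame node where the incidence is active, write $f_\nu(\xi)$ and the type. At the first tame node where it is not active, write ``decoded'' if it is decoded and ``exposed'' otherwise, and stop. Let $\mathcal E$ be the event that $\Pi$ ends with ``decoded''. The point $(w,z)$ and an initial segment of $\Pi$ determine the node and the current sets, and therefore $u$.

Define $\chi=(\chi_1,\dots,\chi_T)$ as follows. Put $\chi_t=0$ if the transcript does not reach a $t$th tame node, or if it records there a step of type $0$ that is not mispredicted. Otherwise let $\chi_t$ be the entry written at that node. There are $12$ possible nonzero symbols. By Lemma~\ref{l:decode}, at most $\Lambda_1L/\log K\le\eta T$ steps have nonzero type. Together with \eqref{f:choice}, this shows that the expected number of nonzero $\chi_t$ is at most $\eta T+3\eta T+1\le5\eta T$. Hence
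\[
\HH(\chi)\le T\big(\hh(5\eta)+5\eta\log12\big)\le\eps L/10\,.
\]
Given $w,z,\chi$ and the earlier entries of $\Pi$, an entry at a tame node is determined. For the entries at wild nodes we drop all conditioning except $w$ and the node. The chain rule and Lemma~\ref{l:wild} then give
\[
\HH(\Pi\mid w,z,\chi)\le\Phi(a,\Xi)\le\gamma(1+\Lambda)L\le\eps L/10\,.
\]
If $\Pi$ reaches a leaf, it determines $\xi$. If it ends with ``exposed'', then $\Pi$ and $(w,z)$ leave at most $r_0$ possibilities for $\xi$. On $\mathcal E$ there are at most $|C|\le e^{\Lambda L}$. Therefore
\[
\HH(\xi\mid w,z)\le\eps L/5+\log r_0+\PP(\mathcal E)\Lambda L\,.
\]
Comparing with \eqref{f:lower}, we get $\PP(\mathcal E)\ge\eps/(2\Lambda)$.

\medskip\noindent{\it Step 3: counting lines.}
On $\mathcal E$ the incidence is active at every step performed. By \eqref{f:choice}, the expected number of active resonant steps is at most $\eta_1T$. So this number exceeds $L/\log^2K$ with probability at most $\eps/(4\Lambda)$. Thus at least $\frac\eps{4\Lambda}|A||B||C|$ incidences are decoded with at most $L/\log^2K$ resonant steps. Lemma~\ref{l:decode} gives
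\[
\frac\eps{4\Lambda}|A||B||C|\le K_2|A|^{\eps/2}\,|C||A+B|\,.
\]
For large $|A|$ this yields $|A+B|\ge|A|^{1-\eps}|B|$.
\end{proof}

\section{Appendix}

We prove Theorem~\ref{t:Vojta}. Only the case of Vojta's conjecture \cite[Conjecture~3.4.3]{V} with empty divisor is needed. It reads as follows.

\medskip
{\it Let $X$ be a smooth projective variety over $\Q$ with canonical divisor $K_X$. Let $\mathcal A$ be an ample divisor and $\delta>0$. Then $h_{K_X}(P)\le\delta\,h_{\mathcal A}(P)+O(1)$ for all $P\in X(\Q)$ outside a proper Zariski closed subset.}
\medskip

Let $X_0$ be the permutohedral toric variety, which compactifies the torus of points $(x_1:\dots:x_r)$ with nonzero coordinates \cite{LM}. For $I\subseteq\{1,\dots,r\}$ with $|I|\ge3$, let $\Delta_I\subset X_0$ be the closure of the locus where the $x_i$, $i\in I$, coincide. It is smooth of codimension $|I|-1$. Blow up the strict transforms of the $\Delta_I$ in order of increasing dimension. The result $\pi:X\to X_0$ is the smooth projective variety $\overline M_{0,r+2}$, see \cite{Ka,Ha}. If $E_I$ are the exceptional divisors, then
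\[
K_X=\pi^*K_{X_0}+\sum_I(|I|-2)E_I\,,\qquad\pi^{-1}(\Delta_I)=\sum_{I'\supseteq I}E_{I'}\,.
\]
Let $x\in\Q_{>0}^r$ have distinct coordinates, and let $P\in X(\Q)$ be the corresponding point. Write $h$ for the usual height on projective space. After scaling, the $x_i$ are divisors of $N(x)$, and the same holds for the $1/x_i$. So $h(x)$ and $h(1/x)$ are at most $\log N(x)$.

The divisor $-K_{X_0}$ is the toric boundary. Its class is the sum of the pull--backs of $\mathcal O(1)$ under $x$ and $1/x$, because $\max-\min$ equals $1$ on the generator of each ray of the fan. Hence
\[
h_{\pi^*K_{X_0}}(P)\ge-2\log N(x)-O(1)\,.
\]
Also $h_{\mathcal A}(P)\ll_r\log N(x)+1$, since $P$ is given by rational functions of $x$ that are regular when the coordinates are nonzero and distinct.

The subscheme $\Delta_I$ is cut out by the equations $x_i/x_{i'}=1$, $i,i'\in I$. So its local height at $p$ is $\log p$ times the number of $m\ge1$ for which the $x_i$, $i\in I$, are all congruent $\mathrm{mod}^*\,p^m$. By downward induction on $I$, the local height of $E_I$ is $\log p$ times the number of $m\ge1$ for which $I$ is exactly one congruence class of indices. These formulas hold up to bounded errors that vanish for almost all $p$. The archimedean local height of $E_I$ is bounded below.

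If $|I_p|\ge3$, then for every $m\le j_p$ the set $I_p$ lies inside one class $\mathrm{mod}^*\,p^m$. Therefore
\[
\sum_I(|I|-2)\,h_{E_I}(P)\ge\sum_p(|I_p|-2)\,j_p\log p-O(1)\,.
\]
With a sufficiently small $\delta$, Vojta's conjecture now bounds the last sum by $\frac52\log N(x)+O_r(1)$ outside a proper closed subset. This gives \eqref{f:G} when $N(x)$ is large. Up to scaling, only finitely many $x$ have $N(x)$ bounded. We take for $F_r$ a nonzero homogeneous polynomial vanishing at these points, on the image of the exceptional set, and on the hyperplanes $x_i=x_{i'}$. \hfill$\Box$

\end{document}
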